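\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\BF}{\mathbb{F}}\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CE}{\mathcal{E}}\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}\newcommand{\CR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fy}{\mathfrak{y}}\newcommand{\fP}{\mathfrak{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Proj}{Proj}
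\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On the torsion subgroups of the Jacobians of Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $J$ be the Jacobian of the Shimura curve of maximal level attached to a quaternion algebra over a totally real field $F$, with discriminant $D$ and $2k>0$ ramified places. We prove that, away from an explicit finite set of primes, the rational torsion subgroup of $J$ is dual to the quotient of $\Sym^kK_2(\CO_F)$ by the Pfaffian of the Steinberg symbols of the fundamental $D$-units. We also determine the kernel of the Eisenstein maximal ideal on $J$. The results are unconditional, except that Leopoldt's conjecture is assumed when $F$ is a non-Galois cubic field and $D=1$.
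\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

For a prime $N$, Ogg computed the order of the difference of the two cusps of $X_0(N)$ in the Jacobian $J_0(N)$, and predicted that this class generates $J_0(N)(\BQ)_{tor}$. Mazur \cite{M} confirmed the prediction by means of the Eisenstein ideal. The generalized Ogg conjecture says that the rational torsion of $J_0(N)$ is cuspidal at every level $N$. Among the steps towards it are the following.

$\bullet$ Ohta \cite{Oh} proved its $p$-part for square-free $N$ and $p\geq5$.

$\bullet$ Ren \cite{Ren} proved its $p$-part for all $N$ and all $p\nmid 6N\prod_{\ell\mid N}(\ell^2-1)$, by showing that $J_0(N)$ has no rational point of such an order $p$.

$\bullet$ Yoo \cite{Y2} proved its $p$-part whenever $p\geq 5$ and $p^2\nmid N$.

$\bullet$ A recent preprint of Najman, Nie, Wei, Zhu and Zou \cite{N} proves the whole conjecture.

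All the other Shimura curves are compact. They have neither cusps nor $q$-expansions, so there is no evident candidate for the torsion subgroup of the Jacobian, and the above methods do not apply. Over $\BQ$, Yoo \cite{Y1} gave conditions for the absence of rational $p$-torsion when the discriminant is a product of two primes. In this article we determine the torsion subgroup over an arbitrary totally real field, in the range of primes analogous to that of \cite{Ren}. It no longer vanishes there: it is governed by the tame kernel $K_2(\CO_F)$.

Let $F$ be a totally real field of degree $n$, discriminant $d_F$ and class number $h_F$. Let $B$ be a quaternion division algebra over $F$, of discriminant $D$, which is split at exactly one real place. The number of ramified places of $B$ is even, and we write it as $2k$. Let $X/F$ be the Shimura curve of maximal level attached to $B^\times/F^\times$, and let $J=\Pic^0(X)$. The group $\CO_F[1/D]^\times/\{\pm1\}$ is free of rank $2k$. Choose a basis $u_1,\dots,u_{2k}$. For an odd prime $p$, the Steinberg symbols $\{u_i,u_j\}$ form an alternating matrix with entries in
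\[C:=K_2(\CO_F[1/D])\otimes\BZ_p .\]
Its Pfaffian is an element $\Pf_{F,D}\in\Sym^kC$, well defined up to sign. For the primes $p$ considered below, $C$ is just $K_2(\CO_F)\otimes\BZ_p$. Our first main result describes the torsion subgroup.

\begin{thm}\label{M1}
Let $p$ be a prime not dividing $6\cdot d_F\cdot h_F\cdot ND\cdot\varpi(D)$, where $\varpi(D)=\prod_{v\mid D}(Nv^2-1)$. If $F$ is a non-Galois cubic field and $D=1$, assume Leopoldt's conjecture for $F$ and $p$. Then
\[J(F)[p^\infty]\simeq\Hom\left(\Sym^kC/\langle\Pf_{F,D}\rangle,\ \BQ_p/\BZ_p\right).\]
\end{thm}

When $k=1$, the torsion is thus dual to the tame kernel modulo the single symbol $\{u_1,u_2\}$. Our second main result describes the kernel of the ideal $\fm$ generated by $p$ and the operators $T_w-Nw-1$ for $w\nmid pD$. It shows that multiplicity one fails as soon as $C$ has rank at least $3$.

\begin{thm}\label{M2}
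Let $p$ be as in Theorem~\ref{M1}. Put $s=\dim_{\BF_p}C/p$, and put $\varepsilon=0$ or $1$ according as the image of $\Pf_{F,D}$ in $\Sym^k(C/p)$ is zero or not. Then $J$ has no subgroup isomorphic to $\mu_p$, and there is an exact sequence of Galois modules
\[0\to(\BZ/p)^{\binom{s+k-1}{k}-\varepsilon}\to J[\fm]\to\mu_p^{\binom{s+k}{k+1}-\varepsilon s}\to0 .\]
\end{thm}

For the simplest cubic fields the Pfaffian vanishes, and the order of the torsion is read off from a zeta value, as in Mazur's theorem.

\begin{cor}\label{cubic}
Suppose that $\ell=a^2-3a+9$ is a prime. Let $F=\BQ(t)$ with $t^3-at^2+(a-3)t+1=0$, and let $D=1$. For every $p\nmid6\ell h_F$ we have $J(F)[p^\infty]\simeq K_2(\CO_F)[p^\infty]$, and the order of this group is the $p$-part of $\zeta_F(-1)$.
\end{cor}

For example, $a=7$ gives the cubic field of conductor $37$. Here $h_F=1$ and $\zeta_F(-1)=-7$, so $J(F)[7^\infty]\simeq\BZ/7$. This agrees with the existence of an elliptic curve over $F$ with good reduction everywhere and a point of order $7$: the Tate normal form with parameter $t$ has unit discriminant $t^7(t-1)^7(t^3-8t^2+5t+1)=-t^8(t-1)^8$.

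The proofs rest on a description of the Tate module. The universal nearly ordinary lifting ring $R$ of $\mu_p\oplus\BZ/p$ is graded by the action of the diagonal torus. We prove that the Eisenstein part of the nearly ordinary Tate module is the sum of the graded pieces $R_k$ and $R_{k+1}$ (Theorem~\ref{structure}). This accounts for the symmetric power. The Pfaffian appears on returning to maximal level, where global reciprocity forces the relations of the lifting ring to come from an alternating matrix.

Several ideas are borrowed. The form of Theorem~\ref{structure} is suggested by the conjecture of Emerton and Zhu on the cohomology of Shimura varieties (see \cite{Z}). Patching at a one-dimensional prime, combined with a connectedness argument, is due to Skinner and Wiles \cite{SW}. We patch with ultraproducts as in \cite{P,NT}; see also \cite{DT} for recent work in the residually reducible case. Proving freeness by patching goes back to Diamond \cite{D}, and identifying a module from its self-duality and a class group is the method of Manning \cite{Ma}. Cup products were brought into the study of the Eisenstein Hecke algebra by Wake and Wang-Erickson \cite{WWE}. The ideals in our Appendix are specializations of those of Huneke and Ulrich \cite{HU}.

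In our situation the residual Frobenius at every Taylor--Wiles prime is scalar, so the usual patching argument is unavailable at the maximal ideal. We patch only at irreducible points, and recover the whole module from a Lefschetz theorem, which we obtain by deforming the equations of $R$ to generic ones.

Section 2 collects known results. In Section 3 we find presentations of the lifting rings, and in Section 4 we determine the nearly ordinary Tate module. The main results are proved in Section 5. A computation in commutative algebra is left to the Appendix.

Notations: From now on $p$ is as in Theorem~\ref{M1}, and $\BF=\BF_p$. We write $\Sigma_0$ for the set of places dividing $pD$, and $G$ for the Galois group of the maximal extension of $F$ unramified outside $\Sigma_0$ and infinity. Decomposition groups are denoted by $G_v$, and $\iota\in G$ is a complex conjugation. We put $f_v=[F_v:\BQ_p]$ for $v\mid p$ and $f_v=0$ for $v\mid D$. The $p$-adic cyclotomic character is $\eps$, its reduction is $\omega$, and $\bar\rho=\mat{\omega}{0}{0}{1}$. A superscript $\pm$ denotes an eigenspace of $\iota$.

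\section{Background materials}

\textbf{2.1. Galois cohomology.} Our assumptions on $p$ give $\omega^2|_{G_v}\neq1$ for $v\in\Sigma_0$. Hence
\begin{equation}\label{loc}
H^0(G_v,\BF(-1))=H^2(G_v,\BF(-1))=0,\qquad\dim H^1(G_v,\BF(-1))=f_v .
\end{equation}
For $\Sigma\subseteq\Sigma_0$, let $H^i_\Sigma(G,M)$ be the cohomology of the shifted cone of the restriction map on cochains $C^\bullet(G,M)\to\bigoplus_{v\in\Sigma}C^\bullet(G_v,M)$. We write $H^i_c$ when $\Sigma=\Sigma_0$. By Poitou--Tate duality, $H^3_c(G,\BZ_p(1))=\BZ_p$, and the cup product makes $H^i(G,M)$ dual to $H^{3-i}_c(G,M^*)$, where $M^*$ is the Cartier dual. If $\Sigma\neq\Sigma_0$, then $H^2(G,M)\to\bigoplus_{v\in\Sigma}H^2(G_v,M)$ is surjective.

By Tate \cite{T}, $C\simeq H^2(G,\BZ_p(2))$, and $\{u,u'\}$ corresponds to the cup product of the Kummer classes. This group is finite, and the same holds over every number field. By Wiles \cite{W2}, the order of $C$ is the $p$-part of $\zeta_F(-1)$.

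\textbf{2.2. Shimura curves.} For a compact open subgroup $K\subseteq\widehat B^\times$, let $X_K/F$ be the canonical model of $B^\times\backslash(\mathbb C\setminus\mathbb R)\times\widehat B^\times/\widehat F^\times K$. It need not be geometrically connected. We have $X=X_K$ when $K$ is the unit group of a maximal order. Let $T(K)$ be the $p$-adic Tate module of $\Pic^0(X_K)$. Hecke operators act on it by the transposes of their usual action on cohomology. Then
\[T(K)\otimes\overline\BQ_p=\bigoplus_\pi\pi^K\otimes\rho_\pi ,\]
where $\pi$ runs over the infinite-dimensional automorphic representations of $B^\times/F^\times$ of parallel weight two. Each $\rho_\pi$ is irreducible, has determinant $\eps$, and is compatible with the local Langlands correspondence at every finite place \cite{Ca,Sa}. We denote by $\fm$ the ideal generated by $p$ and the $T_w-Nw-1$ with $w$ prime to $pD$ and to the level. A representation $\pi$ occurs in $T(K)_\fm$ only if $\rho_\pi$ has semisimplified reduction $\bar\rho$. For a Galois element $g$, the operator $t(g)=g+\eps(g)g^{-1}$ acts on $\rho_\pi$ as the trace of $g$.

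\textbf{2.3. Hida theory.} Let $Q$ be a finite set of primes $q\nmid pD$, each with a quotient $\Delta_q$ of $(\CO_F/q)^\times$ of $p$-power order, and put $\Delta_Q=\prod\Delta_q$. Let $K_r(Q)$ be maximal away from $pQ$ and consist of the matrices $\mat abcd$ satisfying
\[c\equiv0,\ (a/d)^{Nv-1}\equiv1\pmod{p^r}\ \text{ at }v\mid p,\qquad c\equiv0\pmod q,\ a/d\mapsto1\in\Delta_q\ \text{ at }q\in Q.\]
With $e$ the ordinary projector for $\prod_{v\mid p}U_v$, put
\[H_Q=\varprojlim_r e\,T(K_r(Q))_\fm,\qquad H=H_\emptyset .\]
Diamond operators make $H_Q$ a module over $\Lambda[\Delta_Q]$, where $\Lambda=\BZ_p[[\prod_{v\mid p}(1+p\CO_v)]]$ is a power series ring in $n$ variables. Let $\fa$ be the augmentation ideal of $\Lambda$. We need four standard properties (compare \cite{H,W1}).

(H1) $H_Q$ is finite free over $\Lambda[\Delta_Q]$, and taking coinvariants gives the corresponding modules of lower level. In particular $H'=H/\fa H$ is the ordinary $\fm$-adic Tate module of level $\Gamma_0(p)$.

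No hypothesis on $\fm$ is needed here. The group $B^\times/F^\times$ has no element of order $p$, since $[F(\mu_p):F]>2$, so the diamond groups act freely on the curves. The projector $e$ kills homology in degrees $0$ and $2$, where $U_v$ is divisible by $Nv$. Hence Hida's argument with the Hochschild--Serre spectral sequence applies.

(H2) $H_Q$ has a perfect $\Lambda[\Delta_Q]$-bilinear pairing with $(gx,gy)=\eps(g)(x,y)$, for which the operators $U_q$ are self-adjoint. In particular $H_Q^+$ is dual to $H_Q^-$.

At finite level one twists the intersection pairing by the Atkin--Lehner involution at $pQ$. A pairing on the limit exists by compactness.

(H3) Let $\pi$ occur in $H_Q$. For $v\in\Sigma_0$, the representation $\rho_\pi|_{G_v}$ has a residually trivial quotient character $\chi_v$. It is trivial if $v\mid D$. If $v\mid p$, its restriction to inertia is given by the diamond operators (suitably normalized), and at level $\Gamma_0(p)$ we have $\chi_v(\Frob_v)=U_v$. For $q\in Q$, let $\varphi\in G_q$ be a Frobenius element and $U_q$ the operator of the corresponding uniformizer. If $\sigma$ is an inertia element at $q$ with image $[\sigma]\in\Delta_q$, then on $H_Q$ we have
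\begin{equation}\label{atq}
t(\varphi\sigma)=U_q[\sigma]+Nq\,(U_q[\sigma])^{-1},\qquad t(\sigma)=[\sigma]+[\sigma]^{-1}.
\end{equation}

(H4) Put $\delta_Q=\prod_{q\in Q}((Nq+1)^2-t(\varphi_q)^2)$. There are $\Lambda$-linear Galois-equivariant maps in both directions between $(H_Q)_{\Delta_Q}$ and the sum of $2^{\#Q}$ copies of $H$, and both composites equal $\delta_Q$. On that sum, $U_q$ acts by the companion matrix of $X^2-t(\varphi_q)X+Nq$.

These are the degeneracy maps, one of them followed by the adjugate of $\bigotimes_q\mat{Nq+1}{T_q}{T_q}{Nq+1}$. Note that $\delta_Q$ kills the forms which are new at some $q$.

\begin{lem}\label{nonzero}
If $C\neq0$, then $H\neq0$.
\end{lem}
\begin{proof}
We use the mass formula, as in \cite{Mar}. Choose $v\mid p$, and consider the class set of the totally definite quaternion algebra of discriminant $Dv$. Its weights $w_x$ are prime to $p$, and its mass $\sum1/w_x$ is $\zeta_F(-1)$ times a $p$-adic unit, hence divisible by $p$. So the lattice of $\BZ_p$-valued functions with $\sum\phi(x)/w_x=0$ contains a function congruent to $1$. It therefore contains, after extension of scalars, an eigenform with $T_w\equiv Nw+1$ for all $w\nmid Dv$. This congruence excludes the non-trivial one-dimensional representations, so the eigenform is cuspidal. Its Jacquet--Langlands transfer to $B$ is ordinary at all places above $p$ and occurs in $H'$.
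\end{proof}

\textbf{2.4. Graded rings.} A \emph{graded ring} will mean a quotient $R$ of
\[P=\BZ_p[[x_1,\dots,x_h,\ b_1,\dots,b_r,\ c_1,\dots,c_s]],\qquad\deg x_i=0,\quad\deg b_i=-1,\quad\deg c_i=1,\]
by homogeneous elements. The piece $R_0$ is a complete Noetherian local ring, and each $R_j$ is finite over it. We put
\[U(R)=\Spec R_0\setminus V(R_{-1}R_1).\]
On $U(R)$ the module $R_j$ defines a line bundle $\CO(j)=\CO(1)^{\otimes j}$. If $r,s\geq1$, then $P_0$ is a completed cone over a Segre variety, of dimension $h+r+s$. By the K\"unneth formula, $P_j$ is a maximal Cohen--Macaulay $P_0$-module for $-s<j<r$. The scheme $U(P)$ is regular, with canonical sheaf $\CO(r-s)$.

Suppose that $R$ is cut out by $e_{-1},e_0,e_1$ relations of degrees $-1,0,1$, zero relations being allowed. We say that this presentation has \emph{type $(w,d)$} if
\[e_1=s,\qquad r-e_{-1}=w,\qquad h+r+s-e_{-1}-e_0-e_1=d .\]

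\begin{lem}\label{window}
Let $R$ have a presentation of type $(w,d)$ with $s\geq1$, and let $0<j<w$.

(1) If the relations form a regular sequence, then $R_j$ has depth at least $d$.

(2) If $d=1$ and $R_0$ is finite over $\BZ_p$, then $R_j$ is torsion-free.
\end{lem}
\begin{proof}
The degree $j$ part of the Koszul complex has length $\dim P_0-d$. Its terms are sums of modules $P_i$ with $j-s\leq i\leq j+e_{-1}$, so they are maximal Cohen--Macaulay. This proves (1). In case (2), the reduction of this complex modulo $p$ has homology of finite length, and the depth of its terms equals its length. It is acyclic by the lemma of Peskine and Szpiro, so $R_j[p]=0$.
\end{proof}

We will also use two theorems of Grothendieck \cite[X.3.3--3.4 and XIII.2.1]{SGA2}.

(G1) On a Noetherian scheme which is locally a complete intersection, finite \'etale covers extend uniquely across closed subsets of codimension at least $3$. When $2$ is invertible, line bundles of order $2$ therefore extend as well.

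(G2) If $A$ is a complete local domain and $\tau_1,\dots,\tau_\mu$ lie in its maximal ideal, then $\Spec A/(\tau)$ stays connected after removing a closed subset of dimension less than $\dim A-\mu-1$.

\section{Presentations of the lifting rings}

In this section we write down generators and relations for the rings that will be needed. All lifts of $\bar\rho$ are assumed to have determinant $\eps$.

\textbf{3.1.} Let $v\in\Sigma_0$. A lift of $\bar\rho|_{G_v}$ is \emph{ordinary} if it stabilizes a line lifting the first coordinate line. By \eqref{loc} this line is unique, and we let $\chi_v$ be the character of the quotient. The lift is \emph{Steinberg} if moreover $\chi_v=1$. Let $R^v$ be the universal ring of ordinary lifts if $v\mid p$, and of Steinberg lifts if $v\mid D$. Conjugation by the diagonal torus fixes $\bar\rho$. It grades $R^v$, and all the rings below, so that the entries of the universal lift have degrees $\mat{0}{-1}{1}{0}$.

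\begin{lem}\label{local}
If $v\mid D$, then $R^v$ is a power series ring in three variables. If $v\mid p$ and $f=f_v$, then $R^v$ is the quotient of the unrestricted lifting ring by $f$ elements of degree $1$, and
\[R^v\simeq\BZ_p[[x_0,\dots,x_f,\ b_0,\dots,b_f,\ b',c']]/(x_0b_0+\dots+x_fb_f).\]
Here $x_0=\chi_v(\Frob_v)-1$, and $x_1,\dots,x_f$ cut out the locus where $\chi_v$ is unramified. For a Steinberg lift, $b_0$ is a unit times the valuation of the Kummer class of the extension.
\end{lem}
\begin{proof}
Let $v\mid p$. The obstruction to lifting the stable line through a small extension lies in $H^1(G_v,\BF(-1))$, which gives the $f$ equations. An ordinary lift consists of a line (the variable $c'$), a character $\chi$ (the variables $x_i$) and a cocycle for $\eps\chi^{-2}$. The coboundaries split off functorially and give the variable $b'$.

Over $A=\BZ_p[[x_0,\dots,x_f]]$, the cohomology of $\eps\chi^{-2}$ is computed, after any base change, by a complex $A^{f+1}\to A$ in degrees $1$ and $2$. By local duality its cokernel is $A/(x_0,\dots,x_f)$. In a suitable basis the map is therefore $(x_0,\dots,x_f)$, which gives the presentation. When $\chi=1$, the coordinate $b_0$ is the obstruction to deforming the class in the unramified direction. Up to a unit, this is its cup product with the unramified character, that is, its valuation. For $v\mid D$ there are just a line and a cocycle for $\eps$, and the cocycles form a free module of rank two.
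\end{proof}

For $v\mid p$ we rename $x_0$ and $b_0$ as $\xi_v$ and $\beta_v$. We call a lift \emph{flat} if $\chi_v$ is unramified and $\beta_v=0$. The flat and Steinberg conditions are formally smooth and stable under conjugation. Their tangent spaces $L_v\subseteq H^1(G_v,\ad^0\bar\rho)$ have the following components.
\begin{equation}\label{table}
\begin{array}{c|ccc}
&\BF(1)&\BF&\BF(-1)\\ \hline
\text{flat}&\text{classes of units}&\text{unramified classes}&0\\
\text{Steinberg}&\text{all classes}&0&0
\end{array}
\end{equation}

\textbf{3.2.} Let $R$ be the universal ring of lifts $\rho$ of $\bar\rho$ to $G$ which satisfy $\rho(\iota)=\mat{-1}{0}{0}{1}$, and which are ordinary at $p$ and Steinberg at $D$. Let $R^Q$ be the analogous ring with arbitrary ramification allowed at $Q$. The characters $\chi_v$ make $R_0$ a $\Lambda$-algebra. The set $U=U(R)$ is the locus where the trace of $\rho$ is absolutely irreducible.

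The homomorphism
\[\rho:\BZ_p[[G]]\to\CE:=\begin{pmatrix}R_0&R_{-1}\\R_1&R_0\end{pmatrix}\]
is surjective, and $R_0$ is topologically generated by the traces. Indeed, $R$ is generated by the entries of $\rho=\mat abcd$, the image contains the diagonal idempotents and the scalars $t(g)$, and $b(g)c(g')=a(gg')-a(g)a(g')$.

If $\pi$ occurs in $H$, then after diagonalizing $\rho_\pi(\iota)$ and rescaling the basis, $\rho_\pi$ is a point of $R$ by (H3). Since $H$ embeds in a product of such representations, it is an $\CE$-module, and the two actions of $\Lambda$ agree. The same holds for $H_Q$ and $R^Q$. Over $U$ we have $H^+=H^-\otimes\CO(1)$.

Put $R'=R/\fa R$. In this ring $\xi_v\beta_v=0$ for each $v\mid p$. For disjoint sets $\Sigma_1,\Sigma_2$ of places above $p$, put
\[R(\Sigma_1,\Sigma_2)=R'/(\beta_v\text{ for }v\in\Sigma_1,\ \xi_v\text{ for }v\in\Sigma_2).\]
This ring classifies the lifts which are flat at $\Sigma_1$ and Steinberg at $\Sigma_2$.

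We recall how relations arise. Let $\Sigma\subseteq\Sigma_0$, impose a flat or Steinberg condition at each $v\in\Sigma$, and impose nothing at the other places. Write the resulting ring as $P/I$ with a minimal set of variables, and let $\fn$ be the maximal ideal of $P$. The variables of degree $j$ are dual to the Selmer group $H^1_L(\BF(-j))$ defined by \eqref{table}.

By formal smoothness we can choose, for $v\in\Sigma$, homogeneous lifts $\rho_v$ of $\rho|_{G_v}$ to $P$ which satisfy the local conditions. Let $I^2\subseteq I'\subseteq I$, and let $\tilde\rho$ be a continuous set-theoretic lift of $\rho$ to $P/I'$. The cochains $\tilde\rho(g)\tilde\rho(g')\tilde\rho(gg')^{-1}-1$ and $\tilde\rho(g)\rho_v(g)^{-1}-1$ define an obstruction class
\[o\in H^2_\Sigma(G,\ad^0\rho\otimes I/I'),\]
compatible with ring homomorphisms. For $I'=\fn I$, the usual argument shows that it induces injections
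\begin{equation}\label{obs}
\Hom((I/\fn I)_j,\BF)\hookrightarrow H^2_L(\BF(-j))\qquad(j=-1,0,1),
\end{equation}
where $H^2_L$ is the quotient of $H^2_\Sigma$ by the image of $\bigoplus L_v$, and that $I/\fn I$ vanishes in the other degrees.

\begin{prop}\label{type}
The ring $R$ has a presentation of type $(2k+1,n+1)$. If some place above $p$ lies outside $\Sigma_1\cup\Sigma_2$, then $R(\Sigma_1,\Sigma_2)$ has a presentation of type $(2k+1+\#\Sigma_2,1)$. In both cases the minimal number of variables of degree $1$ is $\dim C/p$.
\end{prop}
\begin{proof}
Let $\Sigma\neq\Sigma_0$ be the set of places with a flat or Steinberg condition. For $M=\BF(-j)$ there is an exact sequence
\[0\to H^1_L\to H^1(G,M)\to\bigoplus_\Sigma H^1(G_v,M)/L_v\to H^2_L\to H^2(G,M)\to\bigoplus_\Sigma H^2(G_v,M)\to0 .\]
By the Euler characteristic formulas, the vector of differences $\dim H^1_L-\dim H^2_L$ for $j=-1,0,1$ equals
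\[(n,1,n)+\sum_{v\text{ Steinberg}}(1,-1-f_v,-f_v)+\sum_{v\text{ flat}}(0,-f_v,-f_v).\]
At each remaining place above $p$, the ordinary condition adds $f_v$ relations of degree $1$. Requiring $\chi_v$ to be unramified adds $f_v$ relations of degree $0$. Since $\sum f_v=n$ and $D$ has $2k+1-n$ prime factors, we obtain the stated types. The tangent space in degree $1$ is $H^1_c(G,\BF(-1))$, which is dual to $C/p$.
\end{proof}

\textbf{3.3.} When every local condition is smooth, global reciprocity gives an identity among the relations.

\begin{prop}\label{pfaff}
Suppose that $\Sigma_1\cup\Sigma_2$ contains all the places above $p$. Put $r=2k+\#\Sigma_2$ and $s=\dim C/p$. Then
\[R(\Sigma_1,\Sigma_2)\simeq P/(mb,\psi_1,\dots,\psi_s),\qquad P=\BZ_p[[b_1,\dots,b_r,c_1,\dots,c_s]],\]
where $\psi_l\in P_1$ and $m$ is an alternating $r\times r$ matrix over $P_1$. Moreover $(P/(b,\psi))_j\simeq\Sym^jC$ for $j\geq0$. If $\Sigma_2=\emptyset$, the image of $\Pf(m)$ in $\Sym^kC$ is a unit times $\Pf_{F,D}$.
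\end{prop}
\begin{proof}
Let $u_1,\dots,u_r$ be a basis, modulo $\pm1$, of the units outside $D$ and $\Sigma_2$. We use the same letters for their Kummer classes. Take $\Sigma=\Sigma_0$ above, so that $H^2_L$ is dual to the dual Selmer group. Since $p\nmid h_F$, we find from \eqref{table}:

$\bullet$ in degree $-1$, the Selmer group has basis $u_1,\dots,u_r$ and the dual Selmer group is zero;

$\bullet$ in degree $0$, the Selmer group is zero and the dual Selmer group has basis $u_1,\dots,u_r$;

$\bullet$ in degree $1$, the two groups are $H^1_c(G,\BF(-1))$ and $H^1(G,\BF(2))$, both of dimension $s$.

So $P$ is as stated, and $I$ is generated by elements $\psi_1,\dots,\psi_s$ of degree $1$ together with elements of degree $0$. The latter lie in $P_{-1}P_1$, because $\eps\oplus1$ is a point of our ring. By \eqref{obs} we may take them to be lifts $\phi_i\in I_0$ of
\[u_i\cup o^{(0)}\in I/(b,c)I\qquad(1\leq i\leq r),\]
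where $o^{(0)}$ is the diagonal component of the obstruction class for $I'=(b,c)I$.

The homomorphisms from $(P/(b,\psi))_1$ to $\BQ_p/\BZ_p$ classify locally split lower triangular extensions, that is, elements of $H^1_c(G,\BQ_p/\BZ_p(-1))$. Duality therefore identifies $(P/(b,\psi))_1$ with $C$, in such a way that cup product with the universal class $\mathbf c\in H^1_c(G,C(-1))$ is the identity of $C=H^2(G,\BZ_p(2))$. The $\psi_l$ are linear modulo $(b)$, so $(P/(b,\psi))_j=\Sym^jC$. Put $V=\bigoplus\BZ_pb_i$. After a linear change of the $b_i$, the upper triangular lift over $\BZ_p\oplus V$ has class $\mathbf b=\sum b_iu_i\in H^1(G,V(1))$.

\emph{The leading terms of the $\phi_i$.} Push the obstruction forward to
\[P/((b)^2,(c)^2,\psi)=\BZ_p\oplus V\oplus C\oplus(V\otimes C),\]
where the image of $I$ lies in $V\otimes C$. Use the set-theoretic lift $\tilde\rho=\mat{1}{0}{\mathbf c}{1}\mat{1}{\mathbf b}{0}{1}\mat{\eps}{0}{0}{1}$. Its failure to be multiplicative is the diagonal cocycle $\mathbf b\cup\mathbf c$. If $\mathbf c=\partial z_v$ on $G_v$, then $\mat{1}{0}{-z_v}{1}\mat{\eps}{\mathbf b}{0}{1}\mat{1}{0}{z_v}{1}$ is a local lift of the required kind, and it differs from $\tilde\rho$ by the diagonal cochain $-\mathbf b\cup z_v$. Hence the obstruction is $\pm\mathbf b\cup\mathbf c\in H^2_c(G,V\otimes C)$. A different choice of local lifts alters it only by unramified classes at flat places, and these are orthogonal to the $u_i$. Consequently, with one sign for all $i$,
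\begin{equation}\label{lead}
\phi_i\mapsto\pm\sum_jb_j\otimes\{u_i,u_j\}\in V\otimes C .
\end{equation}

\emph{The identity among the $\phi_i$.} Put $I''=(p,\fn^2)I$, which contains $I^2$. The obstruction class for $\fn I$ lifts to the one for $I''$. It is therefore killed by the connecting map to $H^3_c(G,\ad^0\bar\rho\otimes\fn I/I'')$. This map is the cup product, through the Lie bracket, with the first order deformation $\mat{0}{\mathbf b}{\mathbf c}{0}$. Its $\BF(1)$-component gives $\mathbf b\cup o^{(0)}=0$, that is, $\sum b_i\phi_i\in I''$. Thus
\[\sum_i b_i\phi_i=\sum_i\gamma_i\phi_i+\sum_l\gamma'_l\psi_l,\qquad\gamma_i\in(p,\fn^2)\cap P_{-1},\quad\gamma'_l\in P_{-2}.\]
The elements $b'_i=b_i-\gamma_i$ are new coordinates, so we can write $\gamma'_l=\sum_ib'_i\gamma_{il}$ with $\gamma_{il}\in P_{-1}$. Then $\phi'_i=\phi_i-\sum_l\gamma_{il}\psi_l$ satisfies $\sum b'_i\phi'_i=0$. Exactness of the Koszul complex of $b'$ gives $\phi'=mb'$, with $m$ alternating over $P_1$. This is the required presentation.

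Finally, modulo $(c)$ we have $b'=gb$ for a matrix $g\equiv1\pmod p$ over $\BZ_p$. Let $\bar m$ be the image of $m$ over $C$. By \eqref{lead}, $\bar mg=\pm(\{u_i,u_j\})$. This matrix is alternating, so $g^t\bar m=\bar mg$. The square root $g^{1/2}$ given by the binomial series satisfies the same identity, whence $\bar mg=(g^{1/2})^t\,\bar m\,g^{1/2}$. Taking Pfaffians finishes the proof.
\end{proof}

\textbf{3.4.} Let $Y=\Supp R_1\subseteq\Spec R_0$ and $Z=Y\setminus U$. The next lemma is the only place where Leopoldt's conjecture enters.

\begin{lem}\label{red}
If $n\geq2$, then $\dim Z\leq n-2$.
\end{lem}
\begin{proof}
The ring $R_0/R_{-1}R_1$ classifies the lifts $\eps\chi^{-1}\oplus\chi$. It is a quotient of $\BZ_p[[\Gamma]]$, where $\Gamma$ is the Galois group of the maximal abelian pro-$p$ extension unramified outside $p$ and split at $D$. If $\chi$ has finite order, the fibre of $R_1$ at $\chi$ is dual to $H^1_c(G,\overline\BQ_p(-1)\otimes\chi^2)$. This group vanishes by duality, because $K_2$ of the $pD$-integers of the field cut out by $\chi$ is finite. Every irreducible component of $\Spec\BZ_p[[\Gamma]]$ contains such a point, so $\dim Z\leq\operatorname{rank}\Gamma=n-r_p$. Here $r_p$ is the rank of the closure of $\CO_F[1/D]^\times$ in $\prod_{v\mid p}\CO_v^\times$.

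It remains to see that $r_p\geq2$. If $D\neq1$, take a unit of infinite order and a $D$-unit of norm different from $\pm1$. If $D=1$, then $n$ is odd. For $n\geq5$ we use Waldschmidt's bound $r_p\geq(n-1)/2$ \cite{Wa}. For $n=3$ the inequality is Leopoldt's conjecture, which holds for cyclic fields by \cite{Br}.
\end{proof}

\section{The nearly ordinary Tate module}

The goal of this section is the following theorem. We regard $R_k\oplus R_{k+1}$ as an $\CE$-module of column vectors.

\begin{thm}\label{structure}
There is an isomorphism of $\CE$-modules $H\simeq R_k\oplus R_{k+1}$.
\end{thm}

If $C=0$, then $R_1=0$ by Proposition~\ref{type}. All points of $R$ are then reducible, and both sides vanish. So we assume $C\neq0$, which implies $n\geq2$. Most of the work goes into the next proposition.

\begin{prop}\label{free}
Let $\fp\in U$ be a one-dimensional prime in the support of $H$. Then $H^-_\fp$ is free of rank one over $(R_0)_\fp$.
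\end{prop}

\textbf{4.1. Auxiliary primes.} Choose a local field $\kappa$, of characteristic $0$ or $p$, with integers $O$ and uniformizer $\lambda$, and a local homomorphism $\theta:R\to O$ whose kernel meets $R_0$ in $\fp$. To obtain one, take a point of $\bigoplus R_j$ over $\fp$ and rescale it, over a finite extension, so that $R_1$ and $R_{-1}$ generate the same fractional ideal. Let $\varrho=\theta\circ\rho$, let $W$ be the trace zero matrices over $O$ with the adjoint action, and put $W_m=W/\lambda^m$. Let $G_\infty\subseteq G$ be the kernel of $\eps$.

\begin{lem}\label{gamma}
Let $g=\dim H^1(G,W_\kappa(1))$. There are $\gamma_1,\dots,\gamma_g\in G_\infty$ with $\tr\varrho(\gamma_i)\neq\pm2$ such that $z\mapsto(\tr(z(\gamma_i)\varrho(\gamma_i)))_i$ is an isomorphism from $H^1(G,W_\kappa(1))$ to $\kappa^g$.
\end{lem}
\begin{proof}
The representation $\varrho$ is absolutely irreducible. It is not induced, since $\omega^2\neq1$. Its image is an extension of a cyclic group by a pro-$p$ group, and a finite subgroup of $\mathrm{PGL}_2$ of this kind is reducible or dihedral when $p\geq5$. So the projective image is Zariski dense. As $G/G_\infty$ is abelian, $\varrho(G_\infty)$ is Zariski dense in $\mathrm{SL}_2$.

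Let $z$ be a cocycle with $\tr(z(\gamma)\varrho(\gamma))=0$ for all $\gamma\in G_\infty$ such that $\tr\varrho(\gamma)\neq\pm2$. Each component of the Zariski closure of $(z,\varrho)(G_\infty)$ surjects onto $\mathrm{SL}_2$, so the equality holds on all of $G_\infty$. The first order deformation of $\varrho|_{G_\infty}$ defined by $z$ then has constant trace. By absolute irreducibility it is trivial. Thus $z$ is a coboundary on $G_\infty$, and hence on $G$, because $W_\kappa^{G_\infty}=0$. The functionals in question vanish on coboundaries, and we have shown that they span the dual of $H^1$. Choose a basis among them.
\end{proof}

For each $N\geq1$ choose a set $Q_N=\{q_{1,N},\dots,q_{g,N}\}$ of primes of norm $\equiv1\pmod{p^N}$, with Frobenius elements $\varphi_{i,N}$ whose images in $G$ tend to $\gamma_i$. Take each $\Delta_{q_{i,N}}$ cyclic of order $p^N$, generated by the image of an inertia element $\sigma_{i,N}$. Fix a non-principal ultrafilter on the integers $N$. The words ``almost all $N$'' refer to it.

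\textbf{4.2. The patched ring.} The tangent spaces of the rings $R^{Q_N}$ have bounded dimension. So there is a fixed graded power series ring $\CP$ over $\widehat\bigotimes_vR^v$ with graded surjections $\CP\to R^{Q_N}$. We arrange that fixed elements $t_i,t_i',t_i''\in\CP_0$ map to the traces of $\varphi_{i,N}$, $\varphi_{i,N}\sigma_{i,N}$ and $\sigma_{i,N}$.

Let $R^\infty=\CP/I^\infty$ be the limit of these quotients: modulo each power of the maximal ideal, it equals $R^{Q_N}$ for almost all $N$. The maps $R^{Q_N}\to R$ converge to a surjection $R^\infty\to R$. It sends $t_i$ and $t'_i$ to $t(\gamma_i)$, and $t''_i$ to $2$. Let $A$ be the completed local ring of $R^\infty_0$ at the preimage of $\fp$.

\begin{lem}\label{ring}
If $\dim A\geq n+g$, then $A$ is a complete intersection of dimension $n+g$ which is regular in codimension $2$.
\end{lem}
\begin{proof}
Put $a=3\#\Sigma_0$. The ring $R^{Q_N}[[z_1,\dots,z_a]]$ classifies a lift $\rho$ together with elements $g_v\in\mathrm{PGL}_2$ reducing to $1$, for $v\in\Sigma_0$. Make it an algebra over $R^{loc}=\widehat\bigotimes_vR^v$ through the local lifts $g_v\rho g_v^{-1}$. This structure passes to the limit $R^\square=R^\infty[[z]]$. Extend $\theta$ to these rings by $z\mapsto0$, and let $\fP$ be its kernel in $R^\square$.

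For fixed $m$ and almost all $N$, the $R^{loc}$-derivations from $R^\square$ to $O/\lambda^m$ are those of $R^{Q_N}[[z]]$. Such a derivation is a $W_m$-valued cocycle, unramified outside $\Sigma_0\cup Q_N$ and vanishing at $\iota$, together with a trivialization at each $v\in\Sigma_0$. By the Greenberg--Wiles formula, these derivations form an $O$-module of length
\[m-nm+\sum_{q\in Q_N}\operatorname{length}H^0(G_q,W_m(1))+\operatorname{length}S_{m,N}-\operatorname{length}H^0(G,W_m(1)),\]
where $S_{m,N}\subseteq H^1(G,W_m(1))$ consists of the classes which are trivial at $Q_N$.

For large $N$ we may replace the Frobenius elements by the $\gamma_i$. Each term of the sum is then $m+O(1)$, because $\varrho(\gamma_i)$ has distinct eigenvalues. The length of $S_{m,N}$ is $O(1)$ by Lemma~\ref{gamma}, since the cokernel of $H^1(G,W(1))/\lambda^m\to H^1(G,W_m(1))$ embeds in the torsion of $H^2(G,W(1))$. The implied constants do not depend on $m$. Hence the $R^{loc}$-derivations from $R^\square$ to $\kappa$ have dimension at most $g+1-n$.

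So $R^\square$ is a quotient of $R^{loc}[[w_1,\dots,w_M]]$ by $M-(g+1-n)$ elements $F_i$, and possibly further ones, where $(\partial F_i/\partial w_l)$ has full rank at $\fP$. Let $\CR$ be the local ring of $R^{loc}[[w]]/(F_i)$ at $\fP$. By Lemma~\ref{local}, $\CR$ is cut out of a regular local ring by the $F_i$ and one quadric for each $v\mid p$.

Consider a prime of $\CR$, and suppose that it contains all the variables of exactly $c$ of the quadrics. These variables (at least $4c$ of them), the other quadrics and the $F_i$ have a Jacobian matrix of full rank at that prime. They are thus part of a regular system of parameters. So the height of the prime in the regular ring exceeds the number of equations by at least $3c$, and $\CR$ is regular there if $c=0$. It follows that $\CR$ is a complete intersection and is regular in codimension $2$. In particular it is a domain. Since $\dim R^{loc}=1+2n+a$, we get $\dim\CR=n+g+a+1$.

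Over $U(R^\infty)$, the spectrum of $\bigoplus R^\infty_j$ is a $\mathbb G_m$-torsor, and $R^\infty$ is a completion of this ring. Hence $(R^\infty_0)_\fp\to R^\square_\fP$ is flat. As both primes are one-dimensional, its closed fibre has dimension $a+1$. If $\dim A\geq n+g$, the surjection $\CR\to R^\square_\fP$ is therefore an isomorphism. The asserted properties descend along the flat local map, and pass to the completion by excellence.
\end{proof}

\textbf{4.3. The patched module.} The ranks of the $H_{Q_N}$ need not be bounded, so some care is required. Let $\Lambda_\infty=\Lambda[[y_1,\dots,y_g]]$ act on $H_{Q_N}$ by $1+y_i\mapsto[\sigma_{i,N}]$, and put $\fy=(y_1,\dots,y_g)$. For an open ideal $\fb\subseteq\Lambda_\infty$, the ultraproduct of the modules $H_{Q_N}/\fb$ is free over $\Lambda_\infty/\fb$ by (H1). The inverse limit $M_\infty$ over $\fb$ is thus the completion of a free $\Lambda_\infty$-module. It inherits the pairing (H2), the actions of $\iota$, $\CP_0$ and $\CP_{\pm1}$, and operators $U_1,\dots,U_g$.

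Put $\delta=\prod(4-t_i^2)$. It does not vanish at $\fp$, and it agrees with $\delta_{Q_N}$ modulo $p^N$. By (H4) there are maps between $M_\infty/\fy$ and $H^{2^g}$ with both composites equal to $\delta$. Let $\fq\subseteq\Lambda_\infty$ be generated by $\fy$ and $\fp\cap\Lambda$. The completed local ring $\hat\Lambda$ at $\fq$ is regular of dimension $n+g$. Filtering by powers of $\fy$ and using (H4), we obtain two facts.

(i) If $\fb\supseteq\fy^m$, then $\delta^m(H_{Q_N}/\fb)$ has length bounded independently of $N$. It is thus killed by a fixed power of the maximal ideal of $\CP_0$. Hence $\delta^mI^\infty_0$ kills $M_\infty/\fy^m$.

(ii) The image of $\delta^m$ on the free $\hat\Lambda/\fq^m$-module $M_\infty\otimes\hat\Lambda/\fq^m$ has finite length.

By (ii) and Fitting's lemma, $M_\infty\otimes\hat\Lambda/\fq^m$ is the direct sum of a part on which $\delta$ is nilpotent and a finite free part on which $\delta$ is invertible. The inverse limit of the second parts is finite free over $\hat\Lambda$, and $R^\infty_0$ acts on it by (i). Its pairing is perfect: the pairing on $M_\infty/\fq$ has zero kernel, and the decomposition is orthogonal because $\delta$ is self-adjoint.

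Let $M$ be the direct factor of this limit supported at $\fp$. It is a module over
\[A'=A[U_1,\dots,U_g]/(U_i^2-t_iU_i+1),\]
which is finite \'etale over $A$ since $\delta$ is a unit. Writing $\hat H_\fp$ for the completed localization of $H$, we have by (H4)
\begin{equation}\label{special}
M/\fy M\simeq\hat H_\fp\otimes_AA'.
\end{equation}
By \eqref{atq}, the variable $y_i$ acts on $M$ as the element
\begin{equation}\label{yi}
\frac{t'_i-U_i^{-1}t''_i}{U_i-U_i^{-1}}-1\in A'.
\end{equation}
This element maps to zero in $\hat R_{0,\fp}\otimes_AA'$.

\begin{proof}[Proof of Proposition~\ref{free}]
By \eqref{yi}, the module $M^-$ is finite over $A'$. It is non-zero and free over $\hat\Lambda$, hence Cohen--Macaulay of dimension $n+g$. By Lemma~\ref{ring}, each local factor of $A'$ is a complete intersection, regular in codimension $2$, over which $M^-$ is maximal Cohen--Macaulay.

Every irreducible component of $\Supp H^-$ contains a classical point above $\fa$. The fibre of $H^-$ there is one-dimensional, by multiplicity one and because each $\pi$ contributes a single ordinary line at level $\Gamma_0(p)$. So the fibres of $H^-$ at the generic points of its support are one-dimensional. By \eqref{special}, $M^-$ has rank one on each factor of $A'$.

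An element of $\CP_1$ not killed by $\theta$ gives $M^-\simeq M^+$. The pairing and local duality give
\[M^+\simeq\Hom_{\hat\Lambda}(M^-,\hat\Lambda)\simeq\Hom_{A'}(M^-,A').\]
So the reflexive module $M^-$ restricts to a line bundle of order dividing $2$ on the regular locus. By (G1) it is free of rank one over $A'$.

Now \eqref{special} shows that $\hat H^-_\fp\otimes_AA'$ is free of rank one over $A'/\fy$. The action factors through the quotient $\hat R_{0,\fp}\otimes_AA'$ of $A'/\fy$, so these two rings are equal. We conclude by faithful flatness.
\end{proof}

\textbf{4.4. A generic deformation of the equations.} Take a presentation of $R$ of type $(2k+1,n+1)$. After cancelling variables against relations, we may assume that no relation contains a variable with a unit coefficient.

A relation of degree $1$ has the form $\sum a_lc_l$, with $a_l$ in the maximal ideal of $P_0$. Replace each $a_l$ by $a_l$ plus a new variable of degree $0$. Treat the relations of degree $-1$ in the same way, and add a new variable to each relation of degree $0$. Call all the new variables $\tau_1,\dots,\tau_\mu$. After a change of coordinates we obtain
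\[R=\tilde R/(\tau_1,\dots,\tau_\mu),\qquad\tilde R=\BZ_p[[x,b,c,\mathsf X,\mathsf Y]]/(\mathsf Xc,\ \mathsf Yb),\]
where $\mathsf X$ and $\mathsf Y$ are matrices of independent variables of degree $0$, of sizes $s\times s$ and $(r-2k-1)\times r$. These relations form a regular sequence, and the presentation has type $(2k+1,\mu+n+1)$. Put $\tilde U=U(\tilde R)$ and $\tilde Y=\Supp\tilde R_1$. Then $Y=\tilde Y\cap V(\tau)$.

\begin{lem}\label{generic}
(1) $\tilde Y$ is irreducible of dimension $\mu+n+1$, and $\tilde U$ is regular.

(2) $\Pic(\tilde U)$ has no element of order $2$.

(3) For $0<j\leq2k$, the module $\tilde R_j$ is Cohen--Macaulay with support $\tilde Y$.
\end{lem}
\begin{proof}
The scheme $\mathcal Y=\Proj\bigoplus_{j\geq0}\tilde R_j$ is projective over $\tilde R_0$. Its image is $\tilde Y$ and its closed fibre is $\BP^{s-1}_\BF$, so it is connected. On the chart $c_l=1$, the equations $\mathsf Xc=0$ eliminate a column of $\mathsf X$, and only $\mathsf Yb=0$ remains. Thus $\mathcal Y$ is locally a complete intersection of dimension $\mu+n+1$. The locus $b=0$ has codimension $2k+1\geq3$, and its complement is regular and isomorphic to $\tilde U$. So $\mathcal Y$ is normal, hence irreducible. This proves (1).

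By (G1), a $\mu_2$-torsor on $\tilde U$ extends to $\mathcal Y$. Finite \'etale covers of $\mathcal Y$ are equivalent to those of its closed fibre, so they come from $\BZ_p$. This proves (2). Part (3) follows from (1) and Lemma~\ref{window}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{structure}]
By (G2) and Lemma~\ref{red}, the scheme $U=Y\setminus Z$ is connected. Its closed points are its one-dimensional primes, so by Proposition~\ref{free} the support of $H$ in $U$ is open and closed. It is non-empty by Lemma~\ref{nonzero}. Hence $\CM=H^-|_U$ is a line bundle on all of $U$, and $\dim Y=n+1$.

It follows that $\tau$ is a regular sequence on $\tilde U$ along $U$, and on $\tilde R_j$ for $0<j\leq2k$. So these $R_j$ are Cohen--Macaulay of dimension $n+1$, as are $H^\pm$. Since $Z$ has codimension at least $3$, each of these modules $E$ satisfies
\begin{equation}\label{depth}
\Gamma(U,E)=E,\qquad H^1(U,E)=0 .
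\end{equation}

The scheme $U$ is cut out of $U(P)$ by a regular sequence. By adjunction its canonical sheaf is $\CO(r-s+e_1-e_{-1})=\CO(2k+1)$. By (H2) and local duality,
\[H^+\simeq\Hom_\Lambda(H^-,\Lambda)\simeq\Ext^{e_{-1}+e_0+e_1}_{P_0}(H^-,\omega_{P_0}).\]
On $U$ this reads $\CM(1)\simeq\CM^{-1}(2k+1)$. Therefore
\begin{equation}\label{square}
\CM^{\otimes2}\simeq\CO(2k).
\end{equation}

It remains to take the square root. Let $U_m\subseteq\tilde U$ be defined by the ideal $(\tau)^m$. The $\mu_2$-torsor given by $\CM(-k)$ and \eqref{square} lifts uniquely to each $U_m$. We obtain compatible line bundles $\CM_m$ lifting $\CM$, with $\CM_m^{\otimes2}\simeq\CO(2k)$. The kernel of $\CM_{m+1}\to\CM_m$ is a sum of copies of $\CM$, so by \eqref{depth} the transition maps in
\[\tilde H=\varprojlim\Gamma(U_m,\CM_m)\]
are surjective. The associated graded module is $H^-[\tau_1,\dots,\tau_\mu]$. Thus $\tilde H$ is a finite $\tilde R_0$-module, $\tau$ is regular on it, and $\tilde H/\tau=H^-$. In particular $\tilde H$ is Cohen--Macaulay of dimension $\mu+n+1$. On the regular connected scheme $\tilde U$ it is therefore locally free, and its rank is one.

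Likewise $\varprojlim\Gamma(U_m,\CO(2k))=\tilde R_{2k}$. So we have a map $\tilde H\otimes\tilde H\to\tilde R_{2k}$ which is an isomorphism along $U$. If it vanished on a prime divisor of $\tilde U$, the closure of that divisor would meet $V(\tau)$ in dimension at least $n>\dim Z$, and so would meet $U$. Hence the map is an isomorphism on $\tilde U$.

By Lemma~\ref{generic}(2), $\tilde H|_{\tilde U}\simeq\CO(k)$. Thus $H|_U\simeq\CO(k)\oplus\CO(k+1)$ as $\CE$-modules. As $k+1\leq2k$, taking global sections and applying \eqref{depth} proves the theorem.
\end{proof}

\section{Proof of Theorems~\ref{M1} and \ref{M2}}

\textbf{5.1. The Tate module of $J$.} Let $T=(T_pJ)_\fm$, and let $v_1,\dots,v_d$ be the places above $p$. The abelian variety $J$ has good reduction at each $v_i$, and $p\geq5$ is unramified. By Raynaud's uniqueness theorem for finite flat models, the $p$-divisible group attached to $T$ is ordinary at $v_i$. Let $\alpha_i$ be the unit root of $X^2-T_{v_i}X+Nv_i$, acting on $T$.

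Ordinary stabilization and push-forward give Galois-equivariant maps
\[\eta:T\to H',\qquad\eta':H'\to T,\qquad\eta'\eta=\prod_i(\alpha_i^2-1).\]
At one place $v$ they are $\alpha\pi_1^*-\pi_2^*$ and $\pi_{2*}$, for a suitable labelling of the two degeneracy maps, and the composite is $\alpha T_v-Nv-1=\alpha^2-1$. No eigenvalue of $\alpha_i$ equals $1$, by the Weil bound. So $\eta$ is injective, and $\eta'$ is surjective after inverting $p$.

If $C=0$, then $T=0$ by Theorem~\ref{structure}. Otherwise write $R(\{v_1,\dots,v_d\},\emptyset)=P/(mb,\psi)$ as in Proposition~\ref{pfaff}.

\begin{prop}\label{tate}
If $C\neq0$, then $T\simeq\bar R_k\oplus\bar R_{k+1}$, where $\bar R=P/(mb,\psi,\Pf(m))$.
\end{prop}
\begin{proof}
By Theorem~\ref{structure}, $H'=R'_k\oplus R'_{k+1}$. The ring $R'_0$ is finite over $\BZ_p$, because $U(R')\subseteq\Supp H'$ and $R'_0/R'_{-1}R'_1=\BZ_p$. The last equality holds since $p\nmid h_F$.

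Write $\xi_i,\beta_i$ for $\xi_{v_i},\beta_{v_i}$. The module $H'[1/p]$ is semisimple and is supported at classical points $\pi$. If $\pi$ is unramified at $v_i$, then $\xi_i=\alpha_i-1\neq0$ there, so $\beta_i=0$. If $\pi$ is new at $v_i$, then $\xi_i=0$, and $\beta_i\neq0$ because $\rho_\pi$ is not crystalline. Put $\xi=\xi_1\cdots\xi_d$. Then $\xi H'[1/p]$ is the part of $H'[1/p]$ which is old at every $v_i$, and $\eta\eta'$ is a unit times $\xi$.

We claim that $H'/\xi H'$ is torsion-free. Let $R^{(i)}=R(\{v_1,\dots,v_{i-1}\},\{v_i\})$. Since $\xi_l\beta_l=0$, multiplication by $\xi_1\cdots\xi_{i-1}$ induces surjections
\[R^{(i)}_j\to\xi_1\cdots\xi_{i-1}R'_j\,/\,\xi_1\cdots\xi_iR'_j\qquad(j=k,k+1).\]
By the previous paragraph they are bijective after inverting $p$. Their sources are torsion-free. For $i<d$ this follows from Proposition~\ref{type} and Lemma~\ref{window}(2), and for $i=d$ from Proposition~\ref{pfaff} and Lemma~\ref{HU}(1). So these maps are bijective, and the claim follows.

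The claim gives $\eta(T)\subseteq H'\cap\xi H'[1/p]=\xi H'=\eta\eta'(H')$. Hence $\eta'$ is surjective; this is Ihara's lemma in our situation. It follows that $T$ is the maximal torsion-free quotient of the sum of the pieces of degrees $k$ and $k+1$ of $P/(mb,\psi)$. We have $b_i\Pf(m)\in(mb)$ for every $i$, so $\Pf(m)$ vanishes at the classical points, and its multiples in these pieces are torsion. By Lemma~\ref{HU}(2) there is no other torsion.
\end{proof}

\textbf{5.2. Proof of Theorem~\ref{M1}.} By the Eichler--Shimura relation, $J(F)[p^\infty]$ lies in the $\fm$-part of $J[p^\infty]$. By the Weil pairing it is dual to the coinvariants $T(-1)_G$. If $C=0$, both sides of the theorem vanish, so suppose $C\neq0$.

The element $\iota$ acts by $-1$ on $T^+(-1)$. Hence $T(-1)_G$ is the quotient of $T^-$ by the images of the entries $b(g)$ and $a(g)-\eps(g)$ of $\rho$. The latter lie in $\bar R_{-1}\bar R_1$. Propositions~\ref{tate} and \ref{pfaff} now give
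\[T(-1)_G=\bar R_k/\bar R_{-1}\bar R_{k+1}=\bigl(P/(b,\psi,\Pf(m))\bigr)_k=\Sym^kC/\langle\Pf_{F,D}\rangle .\]
This proves Theorem~\ref{M1}.

In the situation of Corollary~\ref{cubic}, the field $F$ is cyclic of discriminant $\ell^2$, and $t$, $1-t$ are fundamental units \cite{Sh}. So $\Pf_{F,1}=\{t,1-t\}=0$, and the corollary follows from Theorem~\ref{M1} and \S2.1. \qed

\textbf{5.3. Proof of Theorem~\ref{M2}.} We may again assume $C\neq0$. The group $J[\fm]$ is Cartier dual to $T/\fm T$. Since $R_0$ is topologically generated by the traces of Frobenius elements, $\fm$ acts on $T$ as the maximal ideal of $R_0$. With $\bar C=C/p$, Proposition~\ref{tate} gives
\[T^-/\fm=\Sym^k\bar C/\langle\Pf_{F,D}\rangle,\qquad T^+/\fm=\Sym^{k+1}\bar C/\bar C\cdot\Pf_{F,D}.\]
The upper right entries of $\rho$ act as zero on $T/\fm T$, because $\bar R_{-1}\bar R_{k+1}=\bar R_{-1}\bar R_1\bar R_k$. So $T^+/\fm$ is a submodule with trivial action, and $G$ acts on the quotient $T^-/\fm$ by $\omega$. Dualizing and counting dimensions gives the exact sequence.

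A subgroup $\mu_p\subseteq J$ would be killed by $\fm$, and would give a non-zero quotient of $T$ with trivial action. Such a quotient kills $T^-$, and hence also $T^+=\bar R_1T^-$. So there is none. \qed

\begin{remark}
We have not treated non-maximal level, nor the primes dividing $6d_Fh_F\,ND\,\varpi(D)$. When $Nv\equiv1\pmod p$ for some $v\mid D$, the statement of Theorem~\ref{M1} still makes sense with $C=K_2(\CO_F[1/D])\otimes\BZ_p$, and one may ask whether it remains true. The Steinberg condition is then singular, so our proof does not apply. It would also be interesting to find explicit divisors which represent the torsion points, as the cusps do on $X_0(N)$.
\end{remark}

\section{Appendix}

Here we prove the lemma used in Proposition~\ref{tate}.

\begin{lem}\label{HU}
Let $P=\BZ_p[[b_1,\dots,b_r,c_1,\dots,c_s]]$ with $s\geq1$. Let $m$ be an alternating $r\times r$ matrix over $P_1$, and let $\psi_1,\dots,\psi_s\in P_1$. Put $S=P/(mb,\psi)$, and suppose that $S_0$ is finite over $\BZ_p$. Let $k\geq1$ and $j\in\{k,k+1\}$.

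(1) If $r=2k+1$, then $S_j$ is torsion-free.

(2) If $r=2k$, then $(S/\Pf(m))_j$ is torsion-free.
\end{lem}
\begin{proof}
Let $\mathcal Y=\Proj\bigoplus_{i\geq0}P_{-i}$. This is a regular scheme of dimension $r+s$, projective over $P_0$, and the $b_i$ map it to $\BP=\BP^{r-1}_{\BZ_p}$. Let $\CO_j$ be the pull-back of $\CO_\BP(-j)$. Its module of sections is $P_j$, and the dualizing sheaf of $\mathcal Y$ is $\CO_{r-s}$.

Since $m$ is alternating, $mb$ is a section of the kernel $\CK$ of $(b_1,\dots,b_r):\CO_0^r\to\CO_{-1}$. This kernel is the pull-back of $\Omega^1_\BP(1)$. Twist the Koszul complex of the section $(mb,\psi)$ of $\CK\oplus\CO_1^s$ by $\CO_j$, place it in degrees $\leq0$, and let $\mathbb K_j$ be its derived global sections. The cohomology of $\mathbb K_j$ is finite over $\BZ_p$, since the zero scheme of the section is projective over $S_0$. The bundle has rank $r+s-1$ and determinant $\CO_{s+1}$, so Grothendieck duality gives $R\Hom_{\BZ_p}(\mathbb K_j,\BZ_p)\simeq\mathbb K_{r+1-j}$. In particular,
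\begin{equation}\label{dual}
H^0(\mathbb K_j)\text{ is torsion-free if }H^1(\mathbb K_{r+1-j})\text{ is torsion-free.}
\end{equation}

We compute $\mathbb K_j$ for $0<j\leq r$ by the hypercohomology spectral sequence. The terms of the complex are $\bigwedge^i\CK^\vee\otimes\bigwedge^l(\CO_{-1}^s)\otimes\CO_j$, in degree $-i-l$. By flat base change we may compute their cohomology over the polynomial ring. There the part of degree $e$ in the variables $c$ is a sum of copies of the cohomology of
\[\Omega^{r-1-i}_\BP(r-i-j+e+l).\]
By Bott's formula, only two kinds of groups occur:

$\bullet$ groups $H^0$ with $e+l\geq j$, which lie in total degree $\leq0$;

$\bullet$ \emph{exceptional} groups $H^a(\BP,\Omega^a)=\BZ_p$, with $e+l<j$ and $i=r-j+e+l$, which lie in total degree
\begin{equation}\label{degree}
2j-r-1-2e-3l .
\end{equation}

The groups of the first kind contribute $P_j$ in total degree $0$, and the image of those in total degree $-1$ is $(mb,\psi)_j$.

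(1) Let $r=2k+1$. For $j=k,k+1,k+2$, the number \eqref{degree} is never $1$, so $H^1(\mathbb K_j)=0$. For $j=k,k+1$ it is never $-1$, so $S_j$ injects into $H^0(\mathbb K_j)$. Now apply \eqref{dual}.

(2) Let $r=2k$. For $j=k$ the exceptional groups lie in negative degrees, so $H^1(\mathbb K_k)=0$. For $j=k+1$ the only one in non-negative degree is a single copy of $\BZ_p$ in degree $1$. No differential enters or leaves it, so $H^1(\mathbb K_{k+1})=\BZ_p$. By \eqref{dual}, $H^0(\mathbb K_j)$ is torsion-free for $j=k,k+1$. It is the quotient of $S_j$ by the images of the exceptional groups of total degree $-1$.

For $j=k$ there is one such group, with $e=l=0$. For $j=k+1$ they have $e=1$ and $l=0$, and they are its multiples by $c_1,\dots,c_s$. So it suffices to show that, for $j=k$, the image of a generator is a unit times $\Pf(m)$.

As $l=0$, the generator comes from the Koszul complex of $mb$ alone. By functoriality its image is $\vartheta(m)$, where $\vartheta$ is a universal form of degree $k$ over $\BZ_p$ in the entries of an alternating matrix. Specialize to an invertible alternating matrix over a field. The section $mb$ of $\Omega^1_\BP(2)$ then vanishes nowhere, so its Koszul complex is exact. The only non-zero cohomology groups of its terms are $H^{k-1}(\BP,\Omega^{k-1})$ and $H^0(\BP,\CO)$, so the differential $\vartheta$ between them is non-zero. Thus the zeros of $\vartheta$ are zeros of the Pfaffian, both over $\overline\BQ_p$ and over $\overline\BF_p$. The Pfaffian is irreducible of degree $k$, so $\vartheta$ is a unit multiple of it.
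\end{proof}

\end{document}
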